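\documentclass[a4paper,12pt]{amsart}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},heightrounded,textwidth=455pt]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gain}{gain}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Reconstruction of graphs without near-twins]{Reconstruction of graphs without near-twins, and the case of circular-arc graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Reconstruction Conjecture of Kelly and Ulam says that two graphs on at least three vertices are isomorphic whenever they have the same multiset of vertex-deleted subgraphs. We prove it for all $n$-vertex graphs in which the neighbourhoods of every two vertices differ in at least $C\log n$ other vertices, where $C$ is an absolute constant. Such graphs are already determined by their induced subgraphs on $(1-c)n$ vertices, for an absolute constant $c>0$, and $cn/\log n$ exceptional vertices may be allowed. For connected graphs of maximum degree $\Delta$, a difference of $C\log\Delta\log\log\Delta$ vertices is enough. For circular-arc graphs we obtain a criterion without the logarithmic loss, in terms of the number of normalized models.

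The proofs rest on a vertex counterpart of the counting argument that Lov\'asz, M\"uller, and Nash-Williams developed for edge reconstruction.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A circular-arc graph is a graph whose vertices can be represented by arcs of a circle, with two vertices adjacent exactly when their arcs meet. If some point of the circle is left uncovered, we get an interval graph. Questions about isomorphism have usually been answered for interval graphs long before they were answered for circular-arc graphs. Lueker and Booth \cite{LB79} gave a linear-time isomorphism test for interval graphs in 1979. For circular-arc graphs, an algorithm of Hsu \cite{Hsu95} was refuted in \cite{CLM13}, and the problem was solved by Krawczyk \cite{Kra19,Kra24}, who described all normalized models of such a graph.

An older question about isomorphism asks whether it can be read off from proper subgraphs. The \emph{deck} of a graph $G$ is the multiset of the isomorphism types of the graphs $G-v$, $v\in V(G)$. The graph $G$ is \emph{reconstructible} if every graph with the same deck is isomorphic to $G$. Kelly \cite{Kel57} and Ulam \cite{Ula60} conjectured that all graphs on at least three vertices are reconstructible. We refer to \cite{BH77,Bon91} for surveys.

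Most positive results concern classes with a rigid structure. These include trees, disconnected graphs, regular graphs, outerplanar graphs, and maximal planar graphs (see \cite{Bon91}), as well as unit interval graphs \cite{Rim83}. Interval graphs were added to this list only in 2025, by Heinrich, Kiyomi, Otachi, and Schweitzer \cite{HKOS25}. We know of no corresponding result for circular-arc graphs. In another direction, M\"uller \cite{Mul76} and Bollob\'as \cite{Bol90} proved that almost all graphs are reconstructible. Their arguments use the fact that large induced subgraphs of a random graph are asymmetric and pairwise non-isomorphic.

Much more is known when edges are deleted instead of vertices. Extending an argument of Lov\'asz \cite{Lov72}, M\"uller \cite{Mul77} proved that every graph with more than $n\log_2 n$ edges is determined by its edge-deleted subgraphs. No structure is assumed here, only a numerical condition. We are not aware of an earlier theorem of this kind for vertex reconstruction.

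\subsection{Our work}
We prove such a theorem. A vertex $w$ \emph{distinguishes} two other vertices $u$ and $v$ if it is adjacent to exactly one of them. Informally, $u$ and $v$ are \emph{near-twins} if few vertices distinguish them. A graph on $n$ vertices is \emph{$t$-reconstructible} if it is determined, among $n$-vertex graphs, by the multiset of the isomorphism types of its induced subgraphs on $n-t$ vertices. For $t\geq 1$ this property implies reconstructibility. Logarithms are binary, and we do not optimize constants.

\begin{theorem}
\label{thm:main}
Let $G$ be a graph on $n\geq 10^6$ vertices, and let $B$ be a set of at most $10^{-4}n/\log n$ vertices of $G$. Suppose that every two vertices outside $B$ are distinguished by a vertex of $B$ or by at least $10^9\log n$ vertices. Then $G$ is $\lfloor n/5000\rfloor$-reconstructible. In particular, $G$ is reconstructible.
\end{theorem}

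Taking $B=\emptyset$, we see that every graph without near-twins is reconstructible. Taking for $B$ the union of a maximal family of disjoint pairs of near-twins, we see that a counterexample to the conjecture has $\Omega(n/\log n)$ disjoint pairs of vertices, each distinguished by only $O(\log n)$ vertices. The conclusion about a linear number of deleted vertices is false for general graphs, by a construction of N\'ydl \cite{Nyd92}.

For connected graphs the bound can be made independent of $n$.

\begin{theorem}
\label{thm:degree}
There is a constant $C$ with the following property. Let $\Delta\geq 4$, and let $G$ be a connected graph with at least three vertices and maximum degree at most $\Delta$. If every two vertices of $G$ are distinguished by at least $C\log\Delta\log\log\Delta$ vertices, then $G$ is reconstructible.
\end{theorem}

For circular-arc graphs, control over normalized models lets us replace the bound $O(n/\log n)$ on the size of a distinguishing set by a linear one. The terms used in the next statement are recalled in Section~\ref{sec:tools}.

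\begin{theorem}
\label{thm:arcs}
There are constants $c>0$ and $n_0$ with the following property. Let $G$ be a circular-arc graph on $n\geq n_0$ vertices, and let $A\subseteq F\subseteq V(G)$ be such that:
\begin{itemize}
\item $|A|\leq cn$, and every two vertices outside $A$ are distinguished by a vertex of $A$,
\item $|F|\leq n/2$, and $G[F]$ has no twins, no universal vertices, and at most $2^{cn}$ normalized models.
\end{itemize}
Then $G$ is reconstructible. The bound on the number of models holds, in particular, if the overlap graph of $G[F]$ is prime.
\end{theorem}

Here are some direct consequences.

\begin{corollary}
\label{cor:examples}
There is a constant $C$ such that the following statements hold.
\begin{enumerate}
\item \label{item:c4} Every graph on $n\geq 3$ vertices with no cycle of length four and with minimum degree at least $C\log n$ is reconstructible.
\item \label{item:noise} Let $G$ be any graph on $n$ vertices, and let $C\log n/n\leq p\leq 1/2$. Change the adjacency of every pair of vertices independently with probability $p$. The resulting graph is reconstructible with probability $1-o(1)$.
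\item \label{item:random} The intersection graph of $n$ independent uniformly random arcs of a circle is reconstructible with probability $1-o(1)$. The same holds for chords.
\end{enumerate}
\end{corollary}

We do not prove the conjecture in full, not even for circular-arc graphs: graphs with many near-twins are outside the reach of our method. Section~\ref{sec:approaches} explains why some restriction of this kind is unavoidable.

The rest of the paper consists of the following parts:
\begin{itemize}
\item Section~\ref{sec:approaches} compares the structural approach with the counting approach, and outlines our argument.
\item Sections~\ref{sec:preliminaries} and~\ref{sec:tools} fix the notation and state the known results that we use.
\item Section~\ref{sec:near_isomorphisms} shows that a non-reconstructible graph has exponentially many near-isomorphisms, and derives a general criterion for reconstructibility.
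\item Section~\ref{sec:no_near_twins} proves Theorems~\ref{thm:main} and~\ref{thm:degree}.
\item Section~\ref{sec:circular_arc} proves Theorem~\ref{thm:arcs} and the statement on random arcs.
\end{itemize}

\section{Two approaches to the reconstruction problem}
\label{sec:approaches}

\subsection{The structural approach}
To reconstruct a graph from a well-understood class, one usually picks a subgraph $G-v$ and uses the structure of the class to find where $v$ belongs. This is how trees and interval graphs are treated in \cite{Kel57,HKOS25}. For circular-arc graphs the natural tool is the decomposition tree of \cite{Kra19}. The obstacle is that the deletion of a single vertex may change the relations between neighbourhoods, and so the overlap graph and its decomposition.

\subsection{The counting approach}
Suppose that non-isomorphic graphs $G$ and $H$, with $n$ vertices and $m$ edges, have the same edge-deleted subgraphs. Inclusion--exclusion shows that for every set $T$ of edges of $G$ there is a bijection from $V(G)$ to $V(G)$ or to $V(H)$ under which exactly the edges of $T$ fail to be mapped to edges. This is the lemma of Nash-Williams \cite{NW78}, which grew out of \cite{Lov72,Mul77}; see \cite{ACKR89} for a general version. Different sets $T$ need different bijections, so $2^m\leq 2\cdot n!$. This is impossible if $m$ is large.

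The argument does not carry over to vertices as it stands. There are only $2^n$ sets of vertices, far fewer than there are bijections. Moreover, a bijection does not determine a set of vertices at which it fails, because a wrongly mapped pair can be blamed on either of its ends.

\subsection{Our approach}
We keep the inclusion--exclusion and overcome both difficulties. We set aside a large set $R$ of vertices and apply inclusion--exclusion to subsets of $R$ only. For every small set $T\subseteq R$ this yields an embedding of $G-R$ into $G$ or $H$ for which $T$ is \emph{critical}. We then prove two bounds.
\begin{itemize}
\item One embedding has at most $4^d$ critical sets of size at most $d$ (Lemma~\ref{lem:critical}). Thus the ambiguity in assigning blame costs only a constant factor for each vertex of $T$.
\item The embeddings that can have a small critical set are few, provided the vertices of $G-R$ can be listed so that each is almost determined by its adjacency to the earlier ones (Lemma~\ref{lem:few}).
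\end{itemize}
A greedy algorithm finds such a list in every graph without near-twins (Lemma~\ref{lem:greedy}). The idea of identifying vertices by their adjacency to a few chosen ones is standard in isomorphism testing; it was used in this form by Babai \cite{Bab80}.

The proof of Theorem~\ref{thm:main} works without change for tournaments, with ``is adjacent to'' replaced by ``beats''. For tournaments the conjecture is false, as shown by Stockmeyer \cite{Sto77,Koc85}. His examples on $2^k+1$ vertices are built from the tournament on $\{1,\ldots,2^k\}$ in which $i$ beats $j$ if the odd part of $j-i$ is congruent to $1$ modulo $4$. The additional vertex treats all numbers of the same parity alike. For $k\geq 3$, the vertices $i$ and $i+2^{k-1}$ are distinguished by only two vertices, so these tournaments consist almost entirely of near-twins. Hence any proof of the full conjecture must use a difference between graphs and tournaments. Theorem~\ref{thm:main} shows that this is needed only in the presence of many near-twins.

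\section{Preliminaries}
\label{sec:preliminaries}

All graphs are finite and simple. Throughout, $G$ is a graph with vertex set $V$, and $n=|V|$. We write $N(v)$ and $N[v]$ for the open and the closed neighbourhood of $v$. Two vertices are \emph{twins} if they have the same closed neighbourhood, and $v$ is \emph{universal} if $N[v]=V$. The \emph{$k$-deck} of a graph is the multiset of the isomorphism types of its induced subgraphs on $k$ vertices.

An \emph{embedding} of a graph $Y$ into a graph $X$ is an isomorphism from $Y$ to an induced subgraph of $X$. The number of such embeddings is denoted by $\emb(Y,X)$.

Let $Q\subseteq V$. Two vertices $u,v\in V\setminus Q$ belong to the same \emph{$Q$-class} if $N(u)\cap Q=N(v)\cap Q$. The $Q$-classes partition $V\setminus Q$. For $v\notin Q$ we write $\cost_Q(v)$ for the logarithm of the size of the $Q$-class of $v$. The \emph{cost} of a sequence $x_1,\ldots,x_m$ of distinct vertices is
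$$\sum_{i=1}^{m}\cost_{\{x_1,\ldots,x_{i-1}\}}(x_i).$$
A set $R\subseteq V$ is \emph{free} if its vertices have pairwise different neighbourhoods in $V\setminus R$.

\section{Tools}
\label{sec:tools}

\subsection{Kelly's lemma}
\begin{lemma}[\cite{Kel57}]
\label{lem:kelly}
If two graphs $G$ and $H$ on $n$ vertices have the same $k$-deck, then $\emb(Y,G)=\emb(Y,H)$ for every graph $Y$ with at most $k$ vertices.
\end{lemma}
Indeed, every embedding of $Y$ has its image in exactly $\binom{n-|V(Y)|}{k-|V(Y)|}$ sets of $k$ vertices. In particular, the $k$-deck determines all smaller decks.

\subsection{Tail bounds}
We use the bounds of Chernoff and Hoeffding; see \cite{AS16}. If $Z$ is a sum of $N$ independent random variables with values in $\{0,1\}$, and $\mu$ is the mean of $Z$, then
$$\Pr(Z\leq \mu-a)\leq e^{-2a^2/N} \text{ for } a\geq 0, \qquad\text{and}\qquad \Pr(Z\leq \mu/2)\leq e^{-\mu/8}.$$

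\subsection{Normalized models}
This subsection is needed only for Theorem~\ref{thm:arcs}. In all circular-arc models the endpoints of the arcs are pairwise different. Let $Y$ be a circular-arc graph with no twins and no universal vertices. A model of $Y$ is \emph{normalized} if for all distinct vertices $u$ and $v$:
\begin{itemize}
\item the arc of $u$ is contained in the arc of $v$ if and only if $N[u]\subseteq N[v]$,
\item the arcs of $u$ and $v$ cover the circle if and only if $u$ and $v$ are adjacent and no vertex outside $N[u]$ is equal or adjacent to a vertex outside $N[v]$.
\end{itemize}
When counting normalized models, we identify models with the same clockwise order of labelled endpoints. The \emph{overlap graph} of $Y$ joins two vertices if their arcs in a normalized model intersect, are not nested, and do not cover the circle. A graph on at least four vertices is \emph{prime} if every set of at least two, but not all, of its vertices contains two vertices distinguished by a vertex outside the set.

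\begin{theorem}[\cite{Tuc80,Hsu95}, see also \cite{Kra19,Kra24}]
\label{thm:normalization}
Every model of $Y$ can be turned into a normalized one by extending some of its arcs.
\end{theorem}

\begin{theorem}[{\cite[Section 5.3]{Kra19}}]
\label{thm:prime}
If the overlap graph of $Y$ is prime, then $Y$ has exactly two normalized models.
\end{theorem}

\section{Near-isomorphisms of a non-reconstructible graph}
\label{sec:near_isomorphisms}

In this section $R$ is a free set in $G$, and $X$ is a graph on $n$ vertices. For an embedding $\psi$ of $G-R$ into $X$ and a set $S\subseteq R$, let $f_\psi(S)$ be the number of embeddings of $G-S$ into $X$ that extend $\psi$.

\begin{definition}
An embedding $\psi$ of $G-R$ into $X$ is \emph{$d$-extendable} if $f_\psi(T)>0$ for some $T\subseteq R$ with $|T|\leq d$.
\end{definition}

These embeddings are our near-isomorphisms. We bound their number first from below and then from above.

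\subsection{Critical sets}
Fix a set $S_0\subseteq R$.

\begin{definition}
A set $T$ with $S_0\subseteq T\subseteq R$ is \emph{critical} for $\psi$ if
$$\sum_{S_0\subseteq S\subseteq T}(-1)^{|S|}f_\psi(S)\neq 0.$$
\end{definition}

\begin{claim}
\label{claim:critical}
If $T$ is critical for $\psi$, then:
\begin{enumerate}
\item \label{item:positive} $f_\psi(T)>0$,
\item \label{item:relevant} for every $v\in T\setminus S_0$ there is a set $S\subseteq T\setminus\{v\}$ with $f_\psi(S)\neq f_\psi(S\cup\{v\})$.
\end{enumerate}
\end{claim}
\begin{proof}
Some term of the sum is non-zero, so $\psi$ extends to an embedding of $G-S$ for some $S\subseteq T$. Its restriction to $G-T$ proves \eqref{item:positive}. If \eqref{item:relevant} failed for $v$, the terms of $S$ and $S\cup\{v\}$ would cancel for all $S$ not containing $v$, and the sum would vanish.
\end{proof}

\begin{lemma}
\label{lem:critical}
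A $d$-extendable embedding has at most $4^d$ critical sets.
\end{lemma}
\begin{proof}
Let $\psi$ be $d$-extendable. A vertex $w$ of $X$ outside the image of $\psi$ is a \emph{candidate} for $v\in R$ if, for every $x\in V\setminus R$, it is adjacent to $\psi(x)$ exactly when $v$ is adjacent to $x$. Since $R$ is free, no vertex is a candidate for two vertices of $R$.

Let $w$ be a candidate for $u$, and let $w'\neq w$ be a candidate for $v$. We say that $w$ and $w'$ are \emph{in conflict} if $u=v$, or if exactly one of the pairs $uv$ and $ww'$ is an edge of its graph. To extend $\psi$ to an embedding of $G-S$ is the same as to choose a candidate for each vertex of $R\setminus S$ so that no two chosen candidates are in conflict.

Fix one extension of $\psi$ that omits at most $d$ vertices of $G$, and let $K$ be the set of the candidates that it does not use. As $X$ has $n$ vertices, $|K|\leq d$. Of any two candidates in conflict, at least one lies in $K$. Partition $R$ into three sets:
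\begin{itemize}
\item $R_0$,the vertices with no candidate,
\item $R_1$, the vertices with a candidate in $K$,
\item $R_2$, the remaining vertices.
\end{itemize}
We have $|R_1|\leq d$. Two candidates for the same vertex are in conflict, so every $v\in R_2$ has exactly one candidate $w_v$, and $w_v\notin K$. For $k\in K$ put
$$L(k)=\{v\in R_2: w_v \text{ is in conflict with } k\}.$$
None of these sets depends on a critical set.

Now let $T$ be critical for $\psi$. Claim~\ref{claim:critical}.\eqref{item:positive} gives $R_0\subseteq T$. Let $v\in (T\cap R_2)\setminus S_0$, and let $S$ be given by Claim~\ref{claim:critical}.\eqref{item:relevant}. Since $v$ has only one candidate, different extensions of $\psi$ to $G-S$ have different restrictions to $G-(S\cup\{v\})$. As $f_\psi(S)\neq f_\psi(S\cup\{v\})$, some extension $\phi$ of $\psi$ to $G-(S\cup\{v\})$ cannot be extended to $v$. Hence $\phi$ uses a candidate $k$ that is in conflict with $w_v$. Since $w_v\notin K$, we have $k\in K$, and so $v\in L(k)$.

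No vertex $u\in L(k)$ is in the domain of $\phi$, for otherwise $\phi$ would use both $w_u$ and $k$. Therefore $L(k)\subseteq S\cup\{v\}\subseteq T$. We have shown that
$$T=S_0\cup R_0\cup (T\cap R_1)\cup\bigcup\{L(k): k\in K \text{ and } L(k)\subseteq T\}.$$
So $T$ is determined by a subset of $R_1$ and a subset of $K$. There are at most $2^d\cdot 2^d$ choices.
\end{proof}

\subsection{A lower bound on the number of near-isomorphisms}

\begin{lemma}
\label{lem:many}
Let $t\geq 1$ be an integer with $|R|\geq 1025t$. Suppose that a graph $H$ on $n$ vertices has the same $(n-t)$-deck as $G$, but is not isomorphic to $G$. Then the total number of $2t$-extendable embeddings of $G-R$ into $G$ and into $H$ is at least $64^t$.
\end{lemma}
\begin{proof}
For $S\subseteq R$ put
$$D(S)=\emb(G-S,G)-\emb(G-S,H).$$
Every embedding of $G-S$ extends exactly one embedding of $G-R$. Hence
\begin{equation}
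\label{eq:split}
D(S)=\sum_{\psi:\,G-R\to G}f_\psi(S)-\sum_{\psi:\,G-R\to H}f_\psi(S).
\end{equation}
We have $D(\emptyset)>0$, since $G$ embeds into itself but not into $H$. By Lemma~\ref{lem:kelly}, $D(S)=0$ whenever $|S|\geq t$. Let $S_0$ be an inclusion-maximal subset of $R$ with $D(S_0)\neq 0$. Then $|S_0|<t$.

Let $T$ be obtained by adding to $S_0$ any $t$ other vertices of $R$. The maximality of $S_0$ gives
$$\sum_{S_0\subseteq S\subseteq T}(-1)^{|S|}D(S)=(-1)^{|S_0|}D(S_0)\neq 0.$$
By \eqref{eq:split}, $T$ is critical for some embedding $\psi$ of $G-R$ into $G$ or into $H$. Since $|T|\leq 2t$, this embedding is $2t$-extendable by Claim~\ref{claim:critical}.\eqref{item:positive}.

The number of choices for $T$ is at least
$$\binom{|R|-t}{t}\geq\Big(\frac{|R|-t}{t}\Big)^t\geq 1024^t.$$
By Lemma~\ref{lem:critical}, each embedding serves at most $4^{2t}=16^t$ of them.
\end{proof}

\subsection{An upper bound on the number of near-isomorphisms}

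Let $x_1,\ldots,x_m$ be a list of all vertices of $V\setminus R$. Let $C_i$ be the $\{x_1,\ldots,x_{i-1}\}$-class of $x_i$ in $G$, and let $s_i=|C_i|$. The cost of the list is $\log(s_1\cdots s_m)$. The next lemma assumes nothing about $X$ except its number of vertices.

\begin{lemma}
\label{lem:few}
Let $0\leq k\leq m$. For any prescribed images of $x_1,\ldots,x_k$, at most
$$4^d\,(s_{k+1}\cdots s_m)^2$$
embeddings of $G-R$ into $X$ are $d$-extendable and have these images.
\end{lemma}
\begin{proof}
We choose the images of $x_{k+1},\ldots,x_m$ one by one at random. A vertex of $X$ is \emph{available} in step $i$ if it is not the image of an earlier vertex and, for every $j<i$, it is adjacent to the image of $x_j$ exactly when $x_i$ is adjacent to $x_j$. In step $i$ we choose an available vertex uniformly at random, and we stop if there is none. It is enough to show that every $d$-extendable embedding $\psi$ with the prescribed images is produced with probability at least $4^{-d}(s_{k+1}\cdots s_m)^{-2}$.

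Let $\phi$ be an extension of $\psi$ that omits at most $d$ vertices of $G$. Let $Z$ be the set of the vertices of $X$ outside the image of $\phi$, so $|Z|\leq d$. Consider the run that produces $\psi$. If $\phi(u)$ is available in step $i$, then $u\in C_i$. Thus at most $s_i+e_i$ vertices are available in step $i$, where $e_i$ is the number of available vertices in $Z$. By Bernoulli's inequality,
$$s_i+e_i\leq s_i^2+e_i\leq s_i^2\,(1+s_i^{-2})^{e_i}.$$

Suppose that $z\in Z$ is available in steps $i$ and $j$, where $i<j$. Then $x_i$ and $x_j$ have the same neighbours among $x_1,\ldots,x_{i-1}$. It follows that $C_j\subseteq C_i\setminus\{x_i\}$, and so $s_j<s_i$. Hence the steps in which a fixed $z$ is available have pairwise different values of $s_i$, and
$$\prod_{i>k}(s_i+e_i)\leq\prod_{i>k}s_i^2\cdot\Big(\prod_{s\geq 1}(1+s^{-2})\Big)^{|Z|}\leq 4^d\prod_{i>k}s_i^2 .$$
The last step uses $\prod_{s\geq 1}(1+s^{-2})=\sinh(\pi)/\pi<4$. This gives the required bound on the probability of $\psi$.
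\end{proof}

Together, the two bounds give our general criterion.

\begin{theorem}
\label{thm:criterion}
Let $t\geq 1$ be an integer. Suppose that $G$ has a free set $R$ with $|R|\geq 1025t$, and that the vertices of $V\setminus R$ can be listed at cost at most $t-1$. Then $G$ is $t$-reconstructible.
\end{theorem}
\begin{proof}
Let $H$ be a graph on $n$ vertices with the same $(n-t)$-deck as $G$. Apply Lemma~\ref{lem:few} with $k=0$ and $d=2t$, once for $X=G$ and once for $X=H$. The total number of $2t$-extendable embeddings of $G-R$ is at most
$$2\cdot 16^t\cdot 4^{t-1}<64^t.$$
By Lemma~\ref{lem:many}, $H$ is isomorphic to $G$.
\end{proof}

\section{Reconstruction of graphs without near-twins}
\label{sec:no_near_twins}

\subsection{A greedy list}

\begin{lemma}
\label{lem:greedy}
Let $Q_0$ and $R$ be disjoint subsets of $V$, and let $\sigma,d\geq 2$. Suppose that every $Q_0$-class has at most $\sigma$ vertices, and that every two vertices in the same $Q_0$-class are distinguished by at least $d$ vertices outside $R$. Then $R$ is free, and every list of $Q_0$ can be continued to a list of $V\setminus R$ at additional cost at most
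$$\frac{n}{d}\,\big(9\log\sigma+8(1+\log d)\log d\big).$$
\end{lemma}
\begin{proof}
Any two vertices of $R$ are distinguished by a vertex outside $R$, whether or not they lie in the same $Q_0$-class. So $R$ is free.

Let $Q$ be the set of the vertices listed so far, initially $Q=Q_0$. Call the vertices of $V\setminus(Q\cup R)$ \emph{unlisted}. We use the potential
$$\Psi(Q)=\sum_{v\notin Q}\cost_Q(v)=\sum_{C}|C|\log|C|,$$
where $C$ ranges over the $Q$-classes. It never increases as $Q$ grows, and $\Psi(Q_0)\leq n\log\sigma$. Once $\Psi(Q)=0$, the unlisted vertices can be appended at no cost. So suppose that $\Psi(Q)>0$.

An unlisted vertex $x$ divides $C\setminus\{x\}$, for every $Q$-class $C$, into its neighbours and its non-neighbours. Let $m(x,C)$ be the size of the smaller part. We consider two cases.

\smallskip
\textbf{Case 1}: $m(x,C)\geq d$ for some unlisted $x$ and some $Q$-class $C$.
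We append $x$, at cost at most $\log\sigma$. The sum $\sum_C\max(0,|C|-d)$ drops by at least $d$ in such a step. This sum is at most $n$ at the start and never increases. Hence Case~1 occurs at most $n/d$ times, and its total cost is at most $(n/d)\log\sigma$.

\smallskip
\textbf{Case 2}: $m(x,C)<d$ for all unlisted $x$ and all $Q$-classes $C$.
Put $\gain(x)=\Psi(Q)-\Psi(Q\cup\{x\})$ and $h(C)=\max\big(1,\log(|C|/d)\big)$. When $x$ is appended, each vertex in the smaller part of $C$ moves from a class of size $|C|$ to a class of size $m(x,C)\leq\min(|C|/2,d)$. Therefore
$$\gain(x)\geq\sum_C m(x,C)\,h(C).$$

Let $C$ be a $Q$-class with $|C|\geq 2$. Every pair in $C$ is distinguished by at least $d$ vertices outside $R$. None of them lies in $Q$, so they are all unlisted. An unlisted vertex $x$ distinguishes at most $m(x,C)\,|C|$ pairs in $C$. Summing over unlisted $x$, we get
$$\sum_x m(x,C)\geq \frac{d(|C|-1)}{2}\geq\frac{d|C|}{4},
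\qquad\text{and so}\qquad
\sum_x\gain(x)\geq\frac d4\sum_{|C|\geq 2}|C|\,h(C).$$
Since $\log|C|\leq(1+\log d)\,h(C)$, the last expression is at least $d\,\Psi(Q)/(4(1+\log d))$. Since $\log|C|\leq \log d+h(C)$, it is also at least $d\,(\Psi(Q)-n\log d)/4$. On the other hand, $\sum_x\cost_Q(x)\leq\Psi(Q)$. By averaging, there is an unlisted vertex $x$ with
$$\cost_Q(x)\leq
\begin{cases}
\dfrac{8}{d}\,\gain(x) & \text{if } \Psi(Q)\geq 2n\log d,\\[8pt]
\dfrac{4(1+\log d)}{d}\,\gain(x) & \text{otherwise.}
\end{cases}$$
We append this vertex.

The gains in the steps with $\Psi(Q)\geq 2n\log d$ sum to at most $n\log\sigma$. The gains in the later steps sum to at most $2n\log d$. Thus the total cost of Case~2 is at most $(n/d)\big(8\log\sigma+8(1+\log d)\log d\big)$, and the lemma follows.
\end{proof}

\subsection{The choice of a free set}

\begin{lemma}
\label{lem:start}
Let $n\geq 10^6$ and $\sigma\geq 2$. Suppose that $G$ has a set $Q$ of at most $n/2$ vertices such that:
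\begin{itemize}
\item $Q$ can be listed at cost at most $10^{-4}n$,
\item every $Q$-class has at most $\sigma$ vertices,
\item every two vertices in the same $Q$-class are distinguished by at least $10^9\log\sigma$ vertices.
\end{itemize}
Then $G$ is $\lfloor n/5000\rfloor$-reconstructible.
\end{lemma}
\begin{proof}
Put $t=\lfloor n/5000\rfloor$ and $d=(10^9\log\sigma)/4$. Choose a set $R'\subseteq V\setminus Q$ by including each vertex independently with probability $1/2$. A pair of vertices in the same $Q$-class is \emph{bad} if fewer than $d$ of the vertices that distinguish it lie outside $R'$.

There are at most $n\sigma$ pairs within $Q$-classes. Each is distinguished by at least $4d$ vertices, all outside $Q$, so it is bad with probability at most $e^{-d/2}$. The expected number of bad pairs is therefore at most $n\sigma e^{-d/2}\leq 10^{-7}n/\log\sigma$. Also, $|R'|\geq 0.24n$ with probability at least $1-e^{-200}$. By Markov's inequality we can fix $R'$ with $|R'|\geq 0.24n$ and with at most $10^{-6}n/\log\sigma$ bad pairs.

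Let $Q_0$ be obtained from $Q$ by adding one vertex of every bad pair. Each added vertex costs at most $\log\sigma$, so $Q_0$ can be listed at cost at most $(10^{-4}+10^{-6})n$. Put $R=R'\setminus Q_0$. Then $|R|\geq 0.23n\geq 1025t$.

No $Q_0$-class contains a bad pair, so Lemma~\ref{lem:greedy} applies. We have $9\log\sigma/d<10^{-7}$. As $d\geq 2.5\cdot 10^8$, we also have $8(1+\log d)\log d/d<2.6\cdot 10^{-5}$. Hence $R$ is free, and $V\setminus R$ can be listed at cost at most
$$1.3\cdot 10^{-4}n\leq t-1.$$
Theorem~\ref{thm:criterion} completes the proof.
\end{proof}

\subsection{General graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every vertex costs at most $\log n$, so any list of $B$ costs at most $10^{-4}n$. Two vertices in the same $B$-class are not distinguished by a vertex of $B$, so they are distinguished by at least $10^9\log n$ vertices. Apply Lemma~\ref{lem:start} with $Q=B$ and $\sigma=n$.
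\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}.\eqref{item:c4} and \eqref{item:noise}]
Take $C=10^{10}$. In both parts the hypothesis forces $n\geq 10^6$, and we use Theorem~\ref{thm:main} with $B=\emptyset$.

In a graph with no cycle of length four, two vertices have at most one common neighbour. If the minimum degree is at least $C\log n$, they are distinguished by at least $2C\log n-4$ vertices. This proves \eqref{item:c4}.

For \eqref{item:noise}, fix two vertices. After the random change, each other vertex distinguishes them with probability at least $2p(1-p)\geq p$, and these events are independent. So fewer than $(n-2)p/2$ vertices distinguish them with probability at most $e^{-(n-2)p/8}=o(n^{-2})$. Since $(n-2)p/2\geq 10^9\log n$, the union bound finishes the proof.
\end{proof}

\subsection{Connected graphs of bounded degree}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
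Let $C\geq 10^9$ be large and put $\delta=C\log\Delta\log\log\Delta$. The hypothesis gives $n>\delta\geq C$. The degrees of any two vertices sum to at least $\delta$, so all vertices but at most one have degree at least $\delta/2$.

We use the standard random construction of a dominating set \cite{AS16}. Choose every vertex with probability $2\ln\delta/\delta$, and add the vertices that have no chosen neighbour. The expected size of the resulting dominating set is at most
$$\frac{2n\ln\delta}{\delta}+\frac n\delta+1\leq\frac{4n\ln\delta}{\delta}.$$
In a connected graph, as long as a dominating set induces a disconnected subgraph, two of its components can be joined by adding at most two vertices. Hence $G$ has a connected dominating set $Q$ with $|Q|\leq 12n\ln\delta/\delta$.

List $Q$ so that every vertex but the first has an earlier neighbour. The class of such a vertex lies in the neighbourhood of an earlier one, so it has at most $\Delta$ vertices. Since $\ln\delta\leq\ln C+2\log\log\Delta$ and $\log\log\Delta\geq 1$, the cost of the list is at most
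$$\log n+\frac{12n\ln\delta\log\Delta}{\delta}\leq\log n+\frac{12(\ln C+2)}{C}\,n .$$
If $C$ is large enough, this is at most $10^{-4}n$, and $|Q|\leq n/2$. As $Q$ is dominating, every $Q$-class has at most $\Delta$ vertices. Finally, $\delta\geq 10^9\log\Delta$, so Lemma~\ref{lem:start} applies with $\sigma=\Delta$.
\end{proof}

\section{Reconstruction of circular-arc graphs}
\label{sec:circular_arc}

\subsection{Graphs with few normalized models}
The logarithmic loss in Theorem~\ref{thm:main} comes from the $|B|!$ ways of matching the vertices of $B$ with their images. In a circular-arc graph this matching can be recovered from a normalized model and a small amount of additional data.

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
The last sentence of the theorem follows from Theorem~\ref{thm:prime}. For the rest, let $H$ be a graph with the same deck as $G$. Put $R=V\setminus F$, $k=|A|$, and $t=\lfloor n/2050\rfloor$. Then $R$ is free and $|R|\geq 1025t$.

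Let $X\in\{G,H\}$. For every vertex $y$ of $X$, the graph $X-y$ is isomorphic to an induced subgraph of $G$, so it is a circular-arc graph. Fix a model $\mu_y$ of it. The endpoints of $\mu_y$ cut the circle into fewer than $2n$ \emph{gaps}.

We first bound the number of restrictions $\psi|A$, where $\psi$ ranges over the embeddings of $G[F]$ into $X$. Given $\psi$, choose a vertex $y$ outside its image. The arcs $\mu_y(\psi(v))$, $v\in F$, form a model of $G[F]$. By Theorem~\ref{thm:normalization}, there is a normalized model $\nu$ of $G[F]$ with $\mu_y(\psi(v))\subseteq\nu(v)$ for all $v\in F$. Extending its arcs slightly, we may assume that all endpoints of $\nu$ lie in the interiors of gaps. We record the following data:
\begin{enumerate}
\item \label{item:data_y} the vertex $y$ and the set $\psi(A)$,
\item \label{item:data_order} the clockwise order of the labelled endpoints of $\nu$,
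\item \label{item:data_gaps} the multiset of the gaps that contain the $2k$ endpoints of the arcs $\nu(a)$, $a\in A$,
\item \label{item:data_first} the first of these $2k$ endpoints that is met clockwise from a fixed endpoint of $\mu_y$.
\end{enumerate}

We claim that the record determines $\psi|A$. Items \eqref{item:data_order}--\eqref{item:data_first} determine the gap of each endpoint of $\nu(a)$, for every $a\in A$. As $\nu(a)$ contains an arc of $\mu_y$, this tells us which arcs of $\mu_y$ are contained in $\nu(a)$. With \eqref{item:data_y}, we therefore know the set
$$I(a)=\{w\in\psi(A):\mu_y(w)\subseteq\nu(a)\}.$$
Write $a'\preceq a$ if $N[a']\cap F\subseteq N[a]\cap F$. Since $G[F]$ has no twins, $\preceq$ is a partial order on $A$. We check that
\begin{equation}
\label{eq:downset}
I(a)=\{\psi(a'):a'\in A \text{ and } a'\preceq a\}.
\end{equation}
If $a'\preceq a$, then $\mu_y(\psi(a'))\subseteq\nu(a')\subseteq\nu(a)$, because $\nu$ is normalized. Conversely, suppose that $\mu_y(\psi(a'))\subseteq\nu(a)$, and let $b\in N[a']\cap F$. Then $\mu_y(\psi(b))$ meets $\mu_y(\psi(a'))$, so $\nu(b)$ meets $\nu(a)$. Hence $b\in N[a]$, which proves \eqref{eq:downset}. It follows that $\psi(a)$ is the only element of $I(a)$ that belongs to no set $I(a')$ with $a'\prec a$. This proves the claim.

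The number of possible records is at most
$$n\binom nk\cdot 2^{cn}\cdot\binom{4n}{2k}\cdot 2k .$$
Since $k\leq cn$, this is at most $2^{\varepsilon n}$ for large $n$, where $\varepsilon$ tends to $0$ with $c$. We choose $c$ and $n_0$ so that it is less than $4^t/2$.

Now list $F$ starting with the vertices of $A$. All $A$-classes are singletons, so $s_i=1$ for every $i>k$. By Lemma~\ref{lem:few}, each restriction to $A$ is shared by at most $16^t$ embeddings that are $2t$-extendable. Adding the counts for $X=G$ and $X=H$, we obtain fewer than $4^t\cdot 16^t=64^t$ such embeddings. The graphs $G$ and $H$ have the same $(n-t)$-deck, so they are isomorphic by Lemma~\ref{lem:many}.
\end{proof}

\subsection{Random arcs and random chords}
A uniformly random arc runs clockwise from one uniformly random point of the circle to a second, independent one. A uniformly random chord joins the endpoints of such an arc. We give the circle length $1$ and write $|\cdot|$ for length.

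\begin{proof}[Proof of Corollary~\ref{cor:examples}.\eqref{item:random}]
Put $w=n^{-0.6}$ and $\lambda=n^{-0.1}$. Call two arcs \emph{close} if their symmetric difference has length at most $w$. If two arcs are close, then both have length at most $w$, or both have length at least $1-w$, or their corresponding endpoints are within distance $w$. So two independent random arcs are close with probability $O(w^2)$.

Let $B$ consist of the sampled arcs that are longer than $1-\lambda$ or close to another sampled arc. The expected size of $B$ is $O(n\lambda+n^2w^2)=O(n^{0.9})$. Hence $|B|\leq 10^{-4}n/\log n$ with probability $1-o(1)$.

Condition on two sampled arcs $\alpha$ and $\beta$ that are not close and have length at most $1-\lambda$. By symmetry, assume that $|\beta\setminus\alpha|>w/2$. A random arc misses $\alpha$ and has an endpoint in $\beta$ with probability at least
$$\tfrac12\,|\beta\setminus\alpha|\,(1-|\alpha|)\geq \tfrac14\,n^{-0.7}.$$
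By the Chernoff bound and the union bound, with probability $1-o(1)$ every such pair is distinguished by at least $n^{0.3}/10$ arcs. Theorem~\ref{thm:main} now applies.

For chords, let $B$ consist of the chords whose arc is close to another sampled arc or to its complement. The expected size of $B$ is $O(n^{0.8})$. A chord crosses exactly one of the chords of $\alpha$ and $\beta$ if and only if exactly one of its endpoints lies in the symmetric difference of $\alpha$ and $\beta$. If this difference has length $x$ with $w<x<1-w$, the probability of that event is $2x(1-x)\geq w$. We conclude as before.
\end{proof}

\end{document}
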